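\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{que}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{de}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Dil}{\operatorname{Dil}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Dimension of three-dimensional hyperbolic sets]{Variational principle and product formula for the dimension of three-dimensional hyperbolic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a basic set of a $C^\infty$ diffeomorphism of a $3$-manifold, with a dominated splitting into three lines. We show that the Hausdorff dimension of every stable slice $\Lambda^s$ is the supremum of the stable dimensions of the ergodic measures, that the same holds for unstable slices $\Lambda^u$, and that
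$$\dim_H\Lambda=\dim_H\Lambda^s+\dim_H\Lambda^u .$$
The box dimensions exist and add up in the same way. This proves the Hasselblatt--Schmeling conjecture for these sets, with no transversality or genericity assumption. The regularity is sharp: for every finite $r$, both the variational principle and the product formula fail for some $C^r$ horseshoe.
\end{abstract}

\maketitle

\section{Introduction}

Thermodynamic formalism gives a complete account of the dimension of a hyperbolic set on a surface. All stable slices have one dimension and all unstable slices another. Each of the two numbers is a supremum over invariant measures \cite{MM}, and their sum is the dimension of the set. The same is true whenever the dynamics is conformal on the stable and unstable leaves \cite{Pes}. In this paper we take up the first case in which conformality fails, that of three-dimensional manifolds.

Let $f$ be a diffeomorphism of a closed Riemannian manifold $M$. A \emph{basic set} is an infinite, compact, transitive and locally maximal hyperbolic set $\Lambda$. Its \emph{slices} are $\Lambda^s(p)=\Lambda\cap W^s_\loc(p)$ and $\Lambda^u(p)=\Lambda\cap W^u_\loc(p)$, where $p\in\Lambda$ and the local manifolds are small open discs. For an ergodic measure $\mu$ on $\Lambda$, let $\dim^s\mu$ be the dimension of its conditional measures on stable leaves \cite{LY}. We are concerned with the following.

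\begin{que}\label{que}
Do the variational principle
\begin{equation}\label{e-var}
\dim_H\Lambda^s(p)=\sup\{\dim^s\mu:\ \mu \text{ ergodic on }\Lambda\}
\end{equation}
and the product formula
\begin{equation}\label{e-prod}
\dim_H\Lambda=\dim_H\Lambda^s(p)+\dim_H\Lambda^u(p)
\end{equation}
hold for every $p\in\Lambda$?
\end{que}

The model for \eqref{e-var} is a theorem of Kenyon and Peres \cite{KP}. If a compact set $K\subset\mathbb T^2$ is invariant under $\mathrm{diag}(e^a,e^b)$, where $2\le e^a<e^b$ are integers, then
\begin{equation}\label{e-KP}
\dim_HK=\sup_\mu\Big\{\frac1b\,h(\mu)+\Big(\frac1a-\frac1b\Big)h(\pi\mu)\Big\},
\end{equation}
with $\pi$ the first coordinate and $\mu$ invariant on $K$. Feng and Huang \cite{FH} turned \eqref{e-KP} into a variational principle for arbitrary factor maps. They applied it to expanding skew products, and asked about variable rates as in the carpets of \cite{LG}. With three variable rates the dimension can exceed that of all invariant measures, by a result of Das and Simmons \cite{DS}. A two-dimensional stable slice has only two rates, but it presents two other difficulties. The strong stable foliation need not define a factor, and the slice varies with the leaf through holonomies that are only H\"older.

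Formula \eqref{e-prod}, for Hausdorff and for upper box dimension, was conjectured by Hasselblatt and Schmeling \cite{HS} to hold at least generically or under mild hypotheses. Its counterpart for measures is the theorem of Barreira, Pesin and Schmeling \cite{BPS}. After work of Bothe \cite{Bot} and Simon \cite{Sim}, the conjecture was proved for Smale solenoids in \cite{HS}. Mohammadpour, Przytycki and Rams \cite{MPR} proved it for thin triangular nonlinear solenoids satisfying a transversality condition. Without transversality the dimension can depend on arithmetic \cite{PW} and can be discontinuous in $f$ \cite{BDV}.

We answer Question \ref{que} for all smooth basic sets in dimension three with a dominated splitting into three lines. This is an open condition. After replacing $f$ by $f^{-1}$ if necessary, we write the splitting as $E^{ss}\oplus E^c\oplus E^u$, with $E^s=E^{ss}\oplus E^c$. Put
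$$a=-\log\|Df|E^c\|,\qquad b=-\log\|Df|E^{ss}\|,\qquad u=\log\|Df|E^u\|,$$
and let $P$ denote topological pressure on $\Lambda$. The classical theory applies to the unstable slices. They satisfy the variational principle, and their Hausdorff and box dimensions equal the root $d^u$ of $P(-d^uu)=0$. Our main result is the following.

\begin{thm}\label{thm-main}
Let $\Lambda$ be a basic set of a $C^\infty$ diffeomorphism of a $3$-manifold, with a dominated splitting into three lines. Then \eqref{e-var} and \eqref{e-prod} hold for every $p\in\Lambda$. Moreover the box dimensions of $\Lambda$ and of its slices exist, and $\dim_B\Lambda=\dim_B\Lambda^s(p)+\dim_B\Lambda^u(p)$ for every $p\in\Lambda$.
\end{thm}

Outside a degenerate situation we also obtain the value of the dimension. Say that $E^{ss}\oplus E^u$ is \emph{integrable to infinite order} if, for every $k$ and every $p\in\Lambda$, some smooth surface contains an unstable arc around $p$ and has contact of order $k$ with the strong stable curves of all points of $\Lambda$ on that arc. Let $s_0$ be the zero of $s\mapsto P\big(-\min(s,1)\,a-(s-1)^+b\big)$.

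\begin{thm}\label{thm-value}
In the setting of Theorem \ref{thm-main}, either $E^{ss}\oplus E^u$ is integrable to infinite order, or $\dim_H\Lambda=\dim_B\Lambda=d^u+s_0$.
\end{thm}

This is the analogue for diffeomorphisms of a recent theorem of Li, Pan, Tong and Xu \cite{LPTX} on dominated non-integrable surface repellers. Theorem \ref{thm-main} covers the integrable case too, and there smoothness is essential.

\begin{thm}\label{thm-ex}
For every integer $r\ge2$ there is a $C^r$ diffeomorphism of $S^3$ with a horseshoe $\Lambda$, having a dominated splitting into three lines, such that $\dim_H\Lambda^s(p)$ is not constant, \eqref{e-var} fails for some $p$, and \eqref{e-prod} fails for every $p$.
\end{thm}

We now sketch the proof of Theorem \ref{thm-main}. As in \cite{FH}, we start from a Frostman measure, carried by a slice or by $\Lambda$. A telescoping argument in the spirit of \cite{KP} extracts a finite family of words for which an expression of the form \eqref{e-KP} is large. In place of a factor we use the \emph{gap} between two unstable curves, that is, their distance modulo the strong stable foliation. Two words are counted as different if their gap is large on at least one stable leaf.

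We then concatenate the words into a horseshoe, and must show that this count is seen on every stable leaf. The first step is to prove that the gaps vanish only to finite order. This rests on a dichotomy modelled on the templates of Tsujii and Zhang \cite{TZ} and on Eskin, Potrie and Zhang \cite{EPZ}, and on polynomial approximation as in Yomdin's theory \cite{Yom}. The second step is a projection theorem. Results of this kind were proved in \cite{BHR, Wu, LPTX} by additive combinatorics. Ours uses a reverse martingale and an invariance argument borrowed from measure rigidity \cite{KS, BQ}.

Section \ref{s-2} fixes notation and Section \ref{s-3} treats the gaps. The lower and upper bounds for Hausdorff dimension are proved in Sections \ref{s-4} and \ref{s-5}. Section \ref{s-6} deals with box dimension and Theorem \ref{thm-value}, and Section \ref{s-7} contains the example and some questions. The projection theorem is proved in Appendix \ref{s-a}.

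\section{Weak coordinates on stable leaves}\label{s-2}

Except in Section \ref{s-7}, $f$ and $\Lambda$ are as in Theorem \ref{thm-main}. Passing to an iterate and a component, we assume that $f|\Lambda$ is mixing, $0<a<b$ and $u>0$. The letters $c,C$ denote positive constants that may change from line to line. We write $S_n$ for Birkhoff sums and $N_r(\cdot)$ for covering numbers by balls of radius $r$.

We use the following standard facts \cite{HPS, Pes}. Local stable, strong stable and unstable manifolds vary continuously in the $C^\infty$ topology. Unstable slices are uniformly Ahlfors $d^u$-regular, with $d^u>0$. In particular, an unstable arc of radius $\rho\le1$ centred in $\Lambda$ contains $D+1$ points of $\Lambda$ at mutual distances at least $c_D\rho$. Holonomies between unstable slices are bi-Lipschitz, and those between stable slices are bi-H\"older.

Inside each stable leaf, the strong stable foliation is uniformly $C^\infty$. Along each unstable leaf, $E^c\oplus E^u$ extends to a uniformly $C^\infty$ invariant plane field $E^{cu}$. Both facts follow from the $C^r$ section theorem, since in each case a fibre contraction lies over an expansion.

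\begin{lem}\label{lem-pi}
There are uniformly Lipschitz functions $\pi_p:W^s_\loc(p)\to\R$, depending continuously on $p\in\Lambda$ up to sign, such that for $q\in W^s_\loc(p)$:
\begin{itemize}
\item[(i)] $|\pi_p(q)|\asymp \mathrm{dist}(q,W^{ss}_\loc(p))$ and $\pi_{fp}\circ f=\pm e^{-a(p)}\pi_p$;
\item[(ii)] if $q\in\Lambda$, then $\pi_q$ is an affine function of $\pi_p$, with slope $\pm\exp\sum_{n\ge0}(a(f^nq)-a(f^np))$;
\item[(iii)] $d(f^np,f^nq)\asymp e^{-S_na(p)}|\pi_p(q)|+e^{-S_nb(p)}d(p,q)$.
\end{itemize}
\end{lem}

\begin{proof}
The quotient of $W^s_\loc(p)$ by the strong stable foliation is an interval, and $f$ induces uniformly smooth contractions between these intervals. Let $\pi_p$ be the non-stationary linearizing coordinate \cite{KL}, normalized to have derivative of norm one on $E^c(p)$. This gives (i), and (ii) follows from the uniqueness of the linearization.

For (iii), join $q$ by a strong stable arc to a curve through $p$ tangent to a narrow cone around $E^c$. The iterates of this curve remain uniformly transverse to the strong stable foliation, and $f^n$ contracts the arc by a factor $\asymp e^{-S_nb(p)}$.
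\end{proof}

Fix a Markov partition of small diameter. It has the following property \cite{Bow}.
\begin{itemize}
\item[(M)] Two admissible words of equal length coincide if they have the same first symbol, the same last symbol, and intersecting rectangles at every position.
\end{itemize}
For a rectangle $R$, let $\Sigma_R^+$ be the set of forward itineraries $\xi$ starting with $R$ (\emph{futures}). Let $\Sigma_R^-$ be the set of backward itineraries $\omega$ that can precede $R$ (\emph{pasts}). A future and a past code a point $p(\xi,\omega)\in R$, and $R_\xi=p(\xi,\Sigma_R^-)$ is a stable slice of $R$. Every $\Lambda^s(p)$ is covered by finitely many such sets. For each $R$, it also contains a bi-Lipschitz copy of some $R_\xi$.

Fix a past $\omega^0$ and an orientation of $E^c$ on $R$, and put
$$\pi_\xi(\omega)=\pi_{p(\xi,\omega^0)}(p(\xi,\omega)),\qquad \Delta(\omega,\omega')=\sup_{\xi\in\Sigma_R^+}|\pi_\xi(\omega)-\pi_\xi(\omega')| .$$
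For a word $w$ that can precede $R$, let $[w]$ be the set of pasts ending with $w$. Let $a(w)$ and $b(w)$ be the largest Birkhoff sums of $a$ and $b$ along orbit segments coded by $w$. If $w$ starts with $R'$, Lemma \ref{lem-pi} shows that $\pi_\xi([w])$ is an affine image of $\pi_{w\xi}(\Sigma^-_{R'})$ with ratio $\asymp e^{-a(w)}$. It also shows that for $\omega,\omega'\in[w]$,
\begin{equation}\label{e-cyl}
\begin{gathered}
\Delta(\omega,\omega')\le Ce^{-a(w)},\\
d\big(p(\xi,\omega),p(\xi,\omega')\big)\le C\big(|\pi_\xi(\omega)-\pi_\xi(\omega')|+e^{-b(w)}\big).
\end{gathered}
\end{equation}

\begin{lem}\label{lem-prod}
For $Z\subset\Sigma^-_R$ we have $N_r(p(\Sigma_R^+,Z))\le Cr^{-d^u}\sup_\xi N_r(p(\xi,Z))$. Moreover
$$N_r(R)\ge cr^{-d^u}\inf_\xi N_r(R_\xi),\qquad \dim_HR\ge d^u+\inf_\xi\dim_HR_\xi .$$
\end{lem}

\begin{proof}
Divide $\Sigma^+_R$ into $O(r^{-d^u})$ cylinders with expansion $\asymp1/r$. Inside one cylinder, $p(\xi,\omega)$ moves by $O(r)$ as $\xi$ varies. This gives the first claim. The projection of $R$ to an unstable slice along stable leaves is Lipschitz. The other claims therefore follow from Ahlfors regularity and from the slicing inequality \cite[2.10.25]{Fed}, respectively.
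\end{proof}

\section{Gaps between unstable curves}\label{s-3}

\subsection{A dichotomy}

\begin{de}
A rectangle $R$ is \emph{separating} if there are $\delta,C>0$ such that
$$\sup_{\xi\in E}|\pi_\xi(\omega)-\pi_\xi(\omega')|\ge d^C$$
whenever $E\subset\Sigma_R^+$ is $\delta$-dense and $d:=\max_\xi d(p(\xi,\omega),p(\xi,\omega'))<\delta$.
\end{de}

\begin{de}
Let $k\ge1$. A \emph{$k$-adapted atlas} is a family of charts $\kappa_p:[-r,r]^3\to M$, $p\in\Lambda$, with $\kappa_p(0)=p$, which are uniformly $C^\infty$ together with their inverses and satisfy the following in the coordinates $(x,y,z)$.
\begin{itemize}
\item[(i)] The $x$-axis is an arc of $W^u(p)$ parametrized by length, and $E^{cu}=\{dz=0\}$ along it.
\item[(ii)] For $x$ in $X_p:=\{x\in(-r,r):\kappa_p(x,0,0)\in\Lambda\}$, the strong stable curve through $(x,0,0)$ has the form
$$z\mapsto\big(x+O(z),\ c_p(x)z^k+O(z^{k+1}),\ z\big).$$
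\end{itemize}
\end{de}

The functions $c_p$ are defined by (ii). They and the implied constants are uniformly bounded. A $1$-adapted atlas always exists, and $r$ may be decreased at will. Conditions (i) and (ii) pass to $C^\infty$ limits of charts, by continuity of the invariant manifolds and the local product structure.

\begin{pro}\label{pro-dich}
If some rectangle is not separating, then a $k$-adapted atlas exists for every $k$. In particular $E^{ss}\oplus E^u$ is then integrable to infinite order.
\end{pro}

We first describe how $c_p$ transforms. Let $(X,Y,Z)$ be the expression of $f$, or of the identity, between two $k$-adapted charts. On the axis we have $Y=Z=\partial_yZ=0$, while $\alpha=\partial_yY$ and $\beta=\partial_zZ$ are bounded away from zero. Put $e_i(x)=\partial_z^iY(x,0,0)/i!$. Along the strong stable curve of $x\in X_p$,
$$Y=\sum_{i=1}^k e_i(x+O(z))z^i+\alpha(x)c_p(x)z^k+O(z^{k+1}),\qquad Z=\beta(x)z+O(z^2).$$
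The image is a strong stable curve, so $Y=O(z^k)$. By induction on $i<k$, the function $e_i$ vanishes on $X_p$, and it is flat there because $X_p$ has no isolated points. Hence the coefficient in the second chart is
\begin{equation}\label{e-rule}
\tilde c\big(X(x,0,0)\big)=A(x)c_p(x)+B(x),\qquad A=\alpha/\beta^k,\quad B=e_k/\beta^k .
\end{equation}
The functions $A$, $1/A$ and $B$ are uniformly $C^\infty$.

For $p\in\Lambda$ let $x_i=x_i(x)$ be the coordinate of $f^{-i}\kappa_p(x,0,0)$ in the chart at $f^{-i}p$, and let $\rho_i=x_i'(0)$.

\begin{lem}\label{lem-temp}
Given a $k$-adapted atlas, there are $C_0,D_0$ such that for all $p\in\Lambda$ and $n\ge1$, with $t=x_n/\rho_n$,
\begin{equation}\label{e-temp}
c_p(x)=U(x)\big(S(x)+\Pi(t)+\zeta\, c_{f^{-n}p}(x_n)\big),\qquad x\in X_p .
\end{equation}
Here $U$, $1/U$, $S$, the map $x\mapsto t$ and its inverse are $C^\infty$ uniformly in $p$ and $n$. The polynomial $\Pi$ has degree at most $D_0$. Its coefficients and the constant $\zeta$ are $O(e^{C_0n})$, and $\sum_ie^{C_0i}|\rho_i|^{D_0}$ is uniformly bounded.
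\end{lem}

\begin{proof}
Iterating \eqref{e-rule} gives
$$c_p(x)=\sum_{i=1}^nA_1\cdots A_{i-1}B_i+A_1\cdots A_n\,c_{f^{-n}p}(x_n),$$
with $A_i,B_i$ evaluated at $x_i$. Put $U_i=\prod_{j=i}^nA_j(x_j)/A_j(0)$, $U=U_1$ and $\zeta=A_1(0)\cdots A_n(0)$. Each derivative of $x_j$ with respect to $x_i$ decays exponentially in $j-i$. Hence $U_i^{\pm1}$ are uniformly $C^\infty$ functions of $x_i$, and $x_i\mapsto\rho_it$ is a uniformly $C^\infty$ change of variable.

The $i$th term of the sum, divided by $U$, is therefore $\zeta_i\varphi_i(\rho_it)$, with $|\zeta_i|\le e^{C_0i}$ and $\varphi_i$ uniformly $C^\infty$. Choose $D_0$ so that $e^{C_0i}|\rho_i|^{D_0}$ decays exponentially. Then every $t$-derivative of $\sum_i\zeta_i\varphi_i(\rho_it)$ of order above $D_0$ is uniformly bounded. Let $\Pi$ be the Taylor polynomial of this sum of degree $D_0$, and $S$ the remainder.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-dich}]
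Suppose that $R$ is not separating and that a $k$-adapted atlas is given. We construct a $(k+1)$-adapted one in two steps.

{\sl Step 1. For some $p_*\in\Lambda$, the function $c_{p_*}$ has a $C^\infty$ extension near $0$.}

For each $j$ there are a $1/j$-dense set $E\subset\Sigma_R^+$ and pasts $\omega,\omega'$ with $0<d<1/j$ and $|\pi_\xi(\omega)-\pi_\xi(\omega')|<d^j$ on $E$. Let $p=p(\xi^0,\omega)$, where $\xi^0$ is the future of a fixed interior point of $R$. If $r$ is small, the points $p(\xi,\omega)$, $\xi\in E$, give an $o(1)$-dense subset $E'$ of $X_p$ as $j\to\infty$.

Take $n=\lfloor\epsilon\log(1/d)\rfloor$. Here $\epsilon$ is fixed, and so small that $f^{-n}$ expands by at most $d^{-1/2}$ and $e^{C_0n}|\rho_n|^{-1}d^{1/2}\to0$. Since holonomies are bi-H\"older, the distance between $f^{-n}p(\xi,\omega)$ and $f^{-n}p(\xi,\omega')$ lies in $[d^C,d^{1/2}]$ for all $\xi$. In the chart at $f^{-n}p$, the unstable curve carrying the points $f^{-n}p(\xi,\omega')$ is a uniformly $C^\infty$ graph $x\mapsto(x,Y(x),Z(x))$.

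Let $x\in E'$. The corresponding point of this graph has abscissa $\hat x=x_n+O(d^{1/2})$. It lies within $d^{j-1}$ of the strong stable curve through $(x_n,0,0)$. Hence, for large $j$,
$$d^{C+1}\le|Z(\hat x)|\le Cd^{1/2},\qquad c_{f^{-n}p}(x_n)=Y(\hat x)/Z(\hat x)^k+O(d^{1/2}).$$
As $|\hat x|\le d^{c\epsilon}$, the last relation survives when $Y$ and $Z$ are replaced by their Taylor polynomials of a large degree independent of $j$. Put $\hat t=\hat x/\rho_n$. By the choice of $\epsilon$, both $\hat t-t$ and $\Pi(\hat t)-\Pi(t)$ tend to $0$. So \eqref{e-temp} gives
$$c_p(x)/U(x)-S(x)=\Psi_j(\hat t)+o(1),\qquad x\in E',$$
where the $\Psi_j$ are rational functions of bounded degree.

Pass to a subsequence along which $p$, $\kappa_p$, $U$, $S$ and $t$ converge. We may also assume that $\Psi_j$ converges, locally uniformly off a finite set, to a rational function or to $\infty$. The second case is excluded, because the left side is bounded and the sets $E'$ accumulate on an infinite set. Thus in the limit chart the coefficient agrees with a smooth function outside a finite set. Choose $p_*$ outside that set and apply \eqref{e-rule} to the identity map.

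{\sl Step 2. Spreading to all of $\Lambda$.}

By \eqref{e-rule} there is an unstable arc $V$ around $p_*$ such that the functions $c_q$, $q\in V\cap\Lambda$, have uniformly $C^\infty$ extensions to a fixed neighbourhood of $0$. Let $p\in f^n(V\cap\Lambda)$ with $n$ large. The last term in \eqref{e-temp} now has the form $\zeta\varphi(\rho_nt)$ with $\varphi$ uniformly $C^\infty$, and can be absorbed into $S$ and $\Pi$. So $c_p=U\cdot(S+\Pi(t))$ on $X_p$.

Since $c_p$ is bounded and $X_p$ contains $D_0+1$ uniformly separated points, $\Pi$ has bounded coefficients. Thus $c_p$ has a uniformly $C^\infty$ extension $\bar c_p$, and the coordinates $(x,\,y-\bar c_p(x)z^k,\,z)$ are $(k+1)$-adapted on a smaller cube. These points $p$ are dense in $\Lambda$. Limits of their charts give charts at all other points.
\end{proof}

\subsection{Finite order of vanishing}

For $p\in\Lambda$ and $q\in\Lambda^s(p)$, define the \emph{gap} on $\Lambda^u(q)$ by
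$$g(x)=|\pi_{p'}(x)|,\qquad \{p'\}=W^s_\loc(x)\cap W^u_\loc(p).$$
Distances on $W^u_\loc(q)$ are measured by arc length.

\begin{lem}\label{lem-order}
Assume that $k$-adapted atlases exist for all $k$. For each $D\in\N$ there is $\rho_0>0$ with the following property. Let $\rho'\le\rho\le\rho_0$ and $g(q)\ge\rho^D$. If $x_1,\ldots,x_{D+1}\in\Lambda^u(q)$ lie within $\rho/2$ of $q$, and their mutual distances are between $(\rho')^{1+1/(16D)}$ and $\rho'/2$, then $\max_jg(x_j)\ge(\rho')^{2D+1}$.
\end{lem}

\begin{proof}
We first prove the following for small $\rho$.
\begin{itemize}
\item[$(*)$] If $g(x_0)\ge\rho^{D+1/2}$, and $x_1,\ldots,x_{D+1}$ are $\rho^{2+1/(8D)}$-separated and within $\rho$ of $x_0$, then $\max_{j\ge1}g(x_j)\ge\rho^{2D+1}$.
\end{itemize}
Let $n=\lfloor\epsilon\log(1/\rho)\rfloor$, and let $p_0\in W^u_\loc(p)$ lie on the stable leaf of $x_0$. On the unstable arc of radius $\rho$ around $x_0$ put $G=y\circ f^n$, where $y$ is the second coordinate of the $k$-adapted chart at $f^np_0$ and $k\ge2$.

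At points of $\Lambda$ on the axis, $dy$ vanishes on $E^{ss}\oplus E^u$, so it is uniformly nonzero on $E^c$. Also $y=O(z^k)$ on strong stable curves. Hence at the points $x$ of $\Lambda$ on our arc,
$$c_ke^{-Cn}g(x)-C_ke^{-ckn}\le|G(x)|\le C_ke^{-cn}g(x)+C_ke^{-ckn}.$$
Moreover $|G^{(D+1)}|\le C_{k,D}\,e^{C_Dn}$. Choose $\epsilon$ small in terms of $D$, then $k$ large, then $\rho$ small. We get
$$\rho^{1/16}g-\rho^{4D}\le|G|\le g+\rho^{4D},\qquad |G^{(D+1)}|\le\rho^{-1/16}.$$
Lagrange interpolation at $x_1,\ldots,x_{D+1}$ now yields
$$\tfrac12\rho^{D+9/16}\le|G(x_0)|\le(D+1)\rho^{-D-1/8}\max_{j\ge1}|G(x_j)|+\rho^{D+15/16},$$
which implies $(*)$.

To deduce the lemma, put $r_i=\rho^{2^i}$. We claim that for each $i$ some $q_i$ within $r_i/2$ of $x_1$ satisfies $g(q_i)\ge r_i^{D+1/2}$. Take $q_0=q$. To find $q_{i+1}$, apply $(*)$ at scale $r_i$ to $q_i$ and to $D+1$ points of $\Lambda$ that are $c_Dr_{i+1}/2$-separated and within $r_{i+1}/2$ of $x_1$. Finally choose $i$ with $r_{i+1}<\rho'\le r_i$, and apply $(*)$ at scale $r_i$ to $q_i$ and $x_1,\ldots,x_{D+1}$.
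\end{proof}

\section{The proof of Theorem \ref{thm-main}: lower bound}\label{s-4}

A \emph{loop system} at $R$ is a set $\A$ of at least two words of a common large length $N$, each of which starts with $R$ and can precede $R$. We call these words \emph{letters}. Let $\PP$ be the uniform Bernoulli measure on $\Omega=\A^\N$. A sequence $(i_1,i_2,\ldots)\in\Omega$ serves both as the future $i_1i_2\cdots$ and as the past $\cdots i_2i_1$. With this convention $f^Np(i\xi,\omega)=p(\xi,i\omega)$. By (M), the coding is injective on $\Omega\times\Omega$, and on $\{\xi\}\times\Omega$ for each $\xi\in\Sigma^+_R$. Lemma \ref{lem-pi} gives
\begin{equation}\label{e-aff}
\pi_\xi(i\omega)=A_{i\xi}\big(\pi_{i\xi}(\omega)\big),
\end{equation}
where $A_{i\xi}$ is affine. Its slope $\lambda(i\xi)$ is H\"older continuous, and $|\lambda(i\xi)|\asymp e^{-a(i)}$ with constants independent of $\A$. Let $a_-$ and $a_+$ be the minimum and maximum of $-\log|\lambda|$, and let $b_+=\max_ib(i)$. Since $N$ is large, $0<a_-\le a_+\le b_+$.

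For a real random variable $Y$, let $Y_t$ be the dyadic interval that contains it and has length in $(e^{-t}/2,e^{-t}]$. Regard $\pi_\xi$ as a random variable on $(\Omega,\PP)$, with law $\theta_\xi$, and set
$$\HH(t)=\int H\big((\pi_\xi)_t\big)\,d\PP(\xi),\qquad \gamma=\liminf_{t\to\infty}\frac{\HH(t)}t,$$
where $H$ is Shannon entropy. The next result is proved in Appendix \ref{s-a}.

\begin{thm}\label{thm-proj}
Suppose that each letter is assigned at most $Q$ letters, called its neighbours. Suppose that there are $C$, $n_*$ and a set of tuples $(\xi^1,\ldots,\xi^\ell)\in\Omega^\ell$ of positive measure for which
\begin{equation}\label{e-sep}
\max_j|\pi_{v\xi^j}(\omega)-\pi_{v\xi^j}(\omega')|\ge e^{-Cn}
\end{equation}
whenever $n\ge n_*$, $v\in\A^n$, $\omega,\omega'\in\Omega$ and $\omega_1'$ is not a neighbour of $\omega_1$. Then
$$\gamma\ge\min\{1,\ \log(\#\A/Q)/a_+\}.$$
\end{thm}

The number $\gamma$ is an average over the stable leaves of the loop system. A variant of the local entropy averages of Hochman and Shmerkin \cite{HoS} transfers it to all leaves.

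\begin{lem}\label{lem-all}
For each $\epsilon>0$ there are $C$ and $G\subset\Omega$ with $\PP(G)>1-\epsilon$ such that
$$\PP\{\omega\in G:\ \omega|n_1=v,\ |\pi_\xi(\omega)-y|\le e^{-n_2a_+}\}\le C(\#\A)^{-n_1}e^{-(n_2-n_1)\gamma a_-+4\epsilon n_2}$$
for all $\xi\in\Sigma^+_R$, $y\in\R$, $0\le n_1\le n_2$ and $v\in\A^{n_1}$.
\end{lem}

\begin{proof}
Let $L\ge1$ bound the diameters of the sets $\pi_\xi(\Omega)$, and fix $\bar\omega\in\Omega$. For $w\in\A^k$ let $e^{-J(\xi,w)}$ be the proportion of $w'\in\A^k$ with
$$|\pi_\xi(w'\bar\omega)-\pi_\xi(w\bar\omega)|\le4Le^{-ka_-}.$$
The mean of $J$ over $\Omega\times\A^k$ is at least $\HH(ka_-)-O(1)$, and $J$ is bounded and lower semi-continuous in $\xi$. So for large $k$ there is a locally constant $J'\le J$ with mean $\bar J\ge k(\gamma a_--\epsilon)$.

Cut $\omega$ into blocks $w_1,w_2,\ldots$ of $k$ letters. Put $\xi^{(j)}=\omega_{(j-1)k}\cdots\omega_1\xi$ and $J_j=J'(\xi^{(j)},w_j)$. Only boundedly many $J_j$ depend on $\xi$. The ergodic theorem therefore gives $G$ and $C$ such that $|J_1+\cdots+J_l-l\bar J|\le\epsilon l+C$ on $G$, for all $l$ and all $\xi$.

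Suppose that $|\pi_\xi(\omega)-y|\le e^{-n_2a_+}$ and $jk\le n_2$. By \eqref{e-aff}, the event
$$E_j=\{|\pi_{\xi^{(j)}}(w_j\bar\omega)-y_j|\le2Le^{-ka_-}\}$$
occurs, where $y_j$ depends only on $y,\xi,w_1,\ldots,w_{j-1}$. Given $w_1,\ldots,w_{j-1}$, the conditional probability of $E_j$ is at most $e^{-J_j}$ at every point of $E_j$. So the conditional expectation of $e^{J_j}1_{E_j}$ is at most $1$. Multiply over the blocks lying between $n_1$ and $n_2$, and use the estimate on $G$.
\end{proof}

Two points of $p(\xi,\Omega)$ whose pasts differ within the first $n$ letters are at distance at least $ce^{-nb_+}$, by (M) and Lemma \ref{lem-pi}(iii). So Lemma \ref{lem-all} applies to a ball of radius $r$ with $n_1b_+$ and $n_2a_+$ both equal to $\log(1/r)-O(1)$. It follows that for every $\xi\in\Sigma_R^+$ the image of $\PP$ in $R_\xi$ has lower Hausdorff dimension at least
$$s(\A):=\frac{\log\#\A}{b_+}+\Big(\frac1{a_+}-\frac1{b_+}\Big)\gamma a_- .$$
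For $\xi\in\Omega$ these images are the stable conditional measures of the image of $\PP\times\PP$. Averaging that measure over $N$ iterates gives an ergodic measure of $f$. Let $s_*$ be the supremum of $s(\A)$ over all loop systems. With Lemma \ref{lem-prod} we conclude that
\begin{equation}\label{e-lower}
s_*\le\inf_p\dim_H\Lambda^s(p),\qquad s_*\le\sup_\mu\dim^s\mu,\qquad d^u+s_*\le\dim_H\Lambda .
\end{equation}

It remains to produce good loop systems. Let $\W$ be a set of words of length $m$ that can precede $R$. We say that $\W$ has \emph{type} $(\alpha,\beta)$ if $|a(w)-\alpha|\le1$ and $|b(w)-\beta|\le1$ on $\W$. Two words of $\W$ are \emph{neighbours} if the $\Delta$-distance between their cylinders is at most $e^{-\alpha}$.

\begin{pro}\label{pro-real}
Let $\epsilon>0$ and let $m$ be large in terms of $\epsilon$. Let $\W$ have type $(\alpha,\beta)$ and cardinality $e^h$, and suppose that each word has at most $e^q$ neighbours. Then there is a loop system at $R$ with $\gamma a_-/a_+\ge\min\{1,(h-q)/\alpha\}-\epsilon$ and
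$$s(\A)\ge\min\Big\{\frac{h-q}\alpha+\frac q\beta,\ 1+\frac{h-\alpha}\beta\Big\}-\epsilon .$$
If $R$ is separating, this holds with $q=0$ regardless of the number of neighbours.
\end{pro}

\begin{proof}
Fix a small $\epsilon'>0$ and put $m'=\lfloor\epsilon'm\rfloor$. At the cost of lowering $h$ by $O(m')$, we may assume that all words of $\W$ end with the same word $w_*$ of length $m'$. Let $\A$ consist of all admissible words $w'w$, where $w\in\W$ and $w'$ starts with $R$ and has a large fixed length $n_0$. Then $a_\pm=\alpha+O(1)$ and $b_+=\beta+O(1)$, while $\alpha\asymp\beta\asymp m$. By Theorem \ref{thm-proj} it is enough to verify \eqref{e-sep}, with $Q=1$ if $R$ is separating and with $Q=O(e^q)$ otherwise.

Suppose that $R$ is separating. Fix $w\in\W$ and take one $\xi^j$ starting with each of the letters $w'w$. Such tuples have positive measure, and by mixing they are $\delta$-dense if $n_0$ is large. Let $\omega_1\ne\omega_1'$ and $v\in\A^n$. The unstable curves with pasts $v_n\cdots v_1\omega$ and $v_n\cdots v_1\omega'$ are at distance between $e^{-Cn}$ and $e^{-cn}$. So \eqref{e-sep} follows from the separating property and \eqref{e-aff}.

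Suppose that $R$ is not separating. By Proposition \ref{pro-dich} we may use Lemma \ref{lem-order}. Call two letters neighbours if their $\W$-parts are neighbours, and let $\omega_1,\omega_1'$ not be neighbours. Then $|\pi_{\xi^0}(\omega)-\pi_{\xi^0}(\omega')|>e^{-\alpha}$ for some $\xi^0\in\Sigma_R^+$.

Let $g$ be the gap of the pair $f^{-m'}p(\xi^0,\omega)$, $f^{-m'}p(\xi^0,\omega')$. The points $x(\xi)=f^{-m'}p(\xi,\omega')$, $\xi\in\Sigma_R^+$, lie in an arc of length $\rho/2$, where $\rho=e^{-cm'}$, and
$$g(x(\xi))\asymp e^{a(w_*)}|\pi_\xi(\omega)-\pi_\xi(\omega')| .$$
Thus $g(x(\xi^0))\ge\rho^D$ for some $D$ depending only on $\epsilon'$. For large $m$ we have $\rho\le\rho_0(D)$.

Take $\xi^1,\ldots,\xi^{D+1}$ in $D+1$ fixed disjoint cylinders of $\Omega$. By (M) and bounded distortion, the mutual distances of the points $x(v\xi^j)$ are comparable to one another, uniformly in $v\in\A^n$, and lie between $e^{-Cn}$ and $e^{-cn}$. For large $n$, Lemma \ref{lem-order} gives \eqref{e-sep}.
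\end{proof}

\section{The proof of Theorem \ref{thm-main}: upper bound}\label{s-5}

Clearly $\sup_\mu\dim^s\mu\le\sup_p\dim_H\Lambda^s(p)$. In view of \eqref{e-lower}, both \eqref{e-var} and \eqref{e-prod} are consequences of the following.

\begin{pro}
Let $s>0$ and let $R$ be a rectangle. If $\dim_HR_\xi>s$ for some $\xi$, or if $\dim_HR>d^u+s$, then $s_*\ge s$.
\end{pro}

\begin{proof}
Take a Frostman measure on $R_\xi$ or on $R$, lift it to the symbolic space, and let $\nu$ be its marginal on $\Sigma_R^-$. In both cases Lemma \ref{lem-prod} gives
$$\nu(Z)\le Cr^s\sup_\xi N_r(p(\xi,Z))$$
for Borel sets $Z$. We use this with $r=e^{-b(w)}$. By \eqref{e-cyl},
\begin{align}
\nu[w]&\le Ce^{b(w)-a(w)-sb(w)},\label{e-F1}\\
\nu(Z)&\le Ce^{-sb(w)}\quad\text{if } Z\subset[w] \text{ has $\Delta$-diameter } O(e^{-b(w)}).\label{e-F2}
\end{align}

Fix $L\in\N$ and let $m_0\to\infty$. For a past $\omega$, let $w_0$ be its final word of length $m_0$. Let $w_{j+1}$ be its shortest final word with $a(w_{j+1})\ge b(w_j)$. The lengths of $w_0,\ldots,w_L$ increase and are $O_L(m_0)$. Outside a set of measure $1/2$, the numbers $-\log\nu[w_j]$ are $O_L(m_0)$ too.

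Hence there is a set of pasts of measure $e^{-o(m_0)}$ on which the lengths $m_j$ of the $w_j$ are constant, and so are the integer parts $\alpha_j$, $\beta_j$, $h_j$ of $a(w_j)$, $b(w_j)$, $-\log\nu[w_j]$. Let $\W_j$ be the family of words $w_j$ arising from this set. It has type $(\alpha_j,\beta_j)$, and
$$\log\#\W_j=h_j+o(m_0),\qquad \alpha_{j+1}=\beta_j+O(1).$$
Let $e^{q_j}$ be the largest number of neighbours of a word in $\W_j$.

Consider the neighbours of a word $w\in\W_{j+1}$. Their final words of length $m_j$ are neighbours in $\W_j$ of the final word of $w$, so there are at most $e^{q_j}$ of these. The union of the cylinders of the neighbours of $w$ has $\Delta$-diameter $O(e^{-\beta_j})$, and each of these cylinders has mass at least $e^{-h_{j+1}-1}$. Thus \eqref{e-F2} gives $q_{j+1}\le q_j+h_{j+1}-s\beta_j+O(1)$, that is,
$$s\le\frac{h_{j+1}-q_{j+1}}{\alpha_{j+1}}+\frac{q_j}{\beta_j}+o(1).$$

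The ratios $q_j/\beta_j$ lie in an interval $[0,C]$ independent of $L$. So $q_{j-1}/\beta_{j-1}\le q_j/\beta_j+C/L$ for some $1\le j\le L$. For this $j$, the last inequality and \eqref{e-F1} give
$$s\le\min\Big\{\frac{h_j-q_j}{\alpha_j}+\frac{q_j}{\beta_j},\ 1+\frac{h_j-\alpha_j}{\beta_j}\Big\}+\frac CL+o(1).$$
Apply Proposition \ref{pro-real} to $\W_j$, let $m_0\to\infty$, and then let $L\to\infty$.
\end{proof}

\section{Box dimension and the non-integrable case}\label{s-6}

\begin{proof}[End of the proof of Theorem \ref{thm-main}]
Put
$$\tau=\limsup_{\rho\to0}\ \sup_{R,\xi}\frac{\log N_\rho(\pi_\xi(\Sigma_R^-))}{\log(1/\rho)}\le1 .$$
We claim that $N_\rho(\pi_\xi(\Sigma^-_R))=\rho^{-\tau+o(1)}$ uniformly in $R$ and $\xi$. Only the lower bound needs proof.

Let $\epsilon>0$. For arbitrarily small $\rho$ there are $R$, $\xi$ and at least $\rho^{\epsilon-\tau}$ pasts with $\rho$-separated images under $\pi_\xi$. Replace each past by its shortest final word with $a(w)\ge\log(1/\rho)+C$, where $C$ is large. Among these words we find a family of one length and one type with $q=0$ and $h/\alpha\ge\tau-2\epsilon$. Proposition \ref{pro-real} and Lemma \ref{lem-all}, with $n_1=0$, give $N_r(\pi_{\xi'}(\Sigma_R^-))\ge cr^{4\epsilon-\tau}$ for all $r<1$ and all $\xi'\in\Sigma_R^+$. A connecting word transfers this bound to the other rectangles. This proves the claim.

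Let $\mathcal M_r$ be the set of shortest final words with $b(w)\ge\log(1/r)$. A ball of radius $cr$ meets boundedly many of the sets $p(\xi,[w])$, $w\in\mathcal M_r$. Indeed, by Lemma \ref{lem-pi}(iii) the backward orbits of its points stay close along these words. So the lengths of the words differ by $O(1)$, and (M) applies. Together with \eqref{e-cyl} and the claim, this gives
$$N_r(R_\xi)\asymp\sum_{w\in\mathcal M_r}N_r(\pi_\xi[w])=r^{o(1)}\sum_{w\in\mathcal M_r}e^{\tau(b(w)-a(w))}=r^{-d^s+o(1)}$$
uniformly in $\xi$. Here $d^s$ is the root of $P(-\tau a-(d^s-\tau)b)=0$, and the last step is the Gibbs property of this potential. So all stable slices have box dimension $d^s$. Lemma \ref{lem-prod} gives $\dim_B\Lambda=d^u+d^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-value}]
We always have $d^s\le s_0$. For $s_0\ge1$ this follows from $\tau\le1$. For $s_0<1$, cover a slice by the cylinders with $e^{-a(w)}\asymp r$.

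If $E^{ss}\oplus E^u$ is not integrable to infinite order, then every rectangle is separating by Proposition \ref{pro-dich}. By the definition of $s_0$, for large $m$ there is a family of $e^h$ words of length $m$ and of one type $(\alpha,\beta)$ with
$$h\ge\min(s_0,1)\,\alpha+(s_0-1)^+\beta-o(m).$$
Since $\alpha\le\beta$, both $h/\alpha$ and $1+(h-\alpha)/\beta$ are at least $s_0-o(1)$. Proposition \ref{pro-real} gives $s_*\ge s_0$, and \eqref{e-lower} completes the proof.
\end{proof}

\section{An example and final remarks}\label{s-7}

\subsection{Proof of Theorem \ref{thm-ex}}
The weak coordinate of our horseshoe records a run of $k$ binary symbols only when $Lk$ other symbols follow it. A long future of other symbols makes recording free, whereas a recurrent orbit pays for it each time.

Fix $r$. Choose $L\in\N$ so large that, for each fixed $l$,
\begin{equation}\label{e-count}
\sum_{i\le(n+l)/L}\binom ni2^i=O(2^{n/20}).
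\end{equation}
For large $M\in\N$ put $N=M+2$, $m=2N$, $B=\{0,1\}$ and $A=\{2,\ldots,N-1\}$. Set
$$K=\frac{\log2}{2\log(N/M)},\qquad\lambda_1=m^{-K},\qquad\kappa=m^{-(r+1)(L+1)},\qquad\vartheta=\frac{\log2}{\log(1/\lambda_1)} .$$
Take $M$ so large that $K\ge20(r+1)(L+1)$. Then take $\lambda_2<\lambda_1$ with $\log N/\log(1/\lambda_2)\le\vartheta/20$.

The maps $x\mapsto mx-2i$ on $I_i=[2i/m,(2i+1)/m]$, $0\le i<N$, define a Cantor set of dimension $d^u=\log N/\log m$. Its points with itinerary in $A^\N$ form a set of dimension $d^u-\vartheta/2$.

Intervals of generation $j$ are at least $m^{-j}$ apart. So there is a smooth function $\phi_k$ that equals $\kappa^k$ on the intervals of generation $(L+1)k$ with itinerary in $1B^{k-1}A^{Lk}$, vanishes on the other intervals of that generation, and has $C^r$ norm $O(m^{-(L+1)k})$. Then $\phi=\sum_{k\ge1}\phi_k$ is $C^r$. Near $I_i\times[-2,2]^2$ define
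$$f(x,y,z)=(mx-2i,\ \lambda_1y+\epsilon\phi(x),\ \lambda_2z+i/N).$$
For $\epsilon=0$ this is an affine horseshoe, which extends to a diffeomorphism of $S^3$. For small $\epsilon>0$ it extends to a $C^r$ diffeomorphism. Its horseshoe $\Lambda$ has $E^c=\R\partial_y$ and $E^{ss}=\R\partial_z$. The unstable slices have dimension $d^u$. The $z$-coordinates of $\Lambda$ form a set of box dimension at most $\vartheta/20$. The $y$-coordinate of a point with backward orbit $(x_{-j},y_{-j},z_{-j})$ is
$$y=\epsilon\sum_{j\ge1}\lambda_1^{j-1}\phi(x_{-j}).$$

Call a time \emph{active} if the itinerary from that time begins with $B^kA^{Lk}$ for some $k\ge1$. The active times in a run of $B$-symbols form a final segment of the run. If there are $k$ of them, the following run of $A$-symbols has length at least $Lk$. For a given future, the numbers $\phi(x_{-j})$, $j\le n$, are determined by the set of active times in $[-n,-1]$ and the symbols at those times. They depend on the future only through the length of its initial $B$-run. Call a future \emph{special} if it has the form $B^kA^\infty$ with $k\ge0$.

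A non-special future either begins with $B^kA^lB$, where $l\ge1$, or lies in $B^\N$, in which case we put $l=0$. There are then at most $(n+l)/L$ active times in $[-n,-1]$. By \eqref{e-count}, for fixed $k$ and $l$ all the $y$-coordinates lie in one set of upper box dimension at most $\vartheta/20$. Hence each slice $\Lambda\cap\{x=\mathrm{const}\}$ with a non-special future has Hausdorff dimension at most $0.1\vartheta$. The union of these slices has dimension at most $d^u+0.1\vartheta$.

For a special future, the most recent $B$-run of the past adds at most $(n+1)^22^n$ choices. So each special slice has dimension at most $1.1\vartheta$, and their union has dimension at most $d^u+0.6\vartheta$. Conversely, the pasts consisting of $B$-symbols give the $y$-coordinates
$$\epsilon\kappa^k\lambda_1^{-1}\sum_{j\ge1}i_j(\lambda_1\kappa)^j,\qquad i_j\in\{0,1\}.$$
These form a Cantor set of dimension at least $20\vartheta/21$, which is the same for all futures in $A^\N$. Thus the special slices have dimension in $[0.9\vartheta,1.1\vartheta]$, and
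$$d^u+0.4\vartheta\le\dim_H\Lambda\le d^u+0.6\vartheta .$$

Each $\Lambda^s(p)$ is a countable union of affine copies of the slices just considered. So its dimension lies in $[0,0.1\vartheta]\cup[0.9\vartheta,1.1\vartheta]$, and \eqref{e-prod} never holds. Points with itinerary in $A^{\mathbb Z}$ give the second range, and points with non-special future give the first.

Finally, an ergodic measure either gives no mass to special futures, or is carried by $A^{\mathbb Z}$, where $y=0$. In both cases $\dim^s\mu\le0.1\vartheta$. So \eqref{e-var} fails at the points with itinerary in $A^{\mathbb Z}$. \qed

\subsection{}
All rates in this example are constant, as in \eqref{e-KP}. What breaks down is Lemma \ref{lem-order}, which we need for arbitrarily large $D$.

We close with two questions that this paper does not settle. Is Theorem \ref{thm-main} true without domination? Is it true in dimension four when both $E^s$ and $E^u$ split into two lines?

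\appendix

\section{A projection theorem}\label{s-a}

Here we prove Theorem \ref{thm-proj}. The map $T(\xi,i\omega)=(i\xi,\omega)$ is a Bernoulli shift on $(\Omega^2,\PP^2)$. Put
$$\lambda_n(\xi,\omega)=\lambda(\omega_1\xi)\lambda(\omega_2\omega_1\xi)\cdots\lambda(\omega_n\cdots\omega_1\xi),\qquad A_\xi^n=A_{\sigma^{n-1}\xi}\circ\cdots\circ A_\xi,$$
where $\sigma$ is the shift on $\Omega$. We write $\Dil_c\eta$ and $\Tr_v\eta$ for the images of a Radon measure $\eta$ on $\R$ under $y\mapsto cy$ and $y\mapsto y-v$. Fix $\chi\in C_c(\R)$ with $\chi\ge0$ and $\chi(0)>0$, and put $\eta^*=\eta/\eta(\chi)$. Convergence of Radon measures is vague convergence.

Let $\eta^n_{\xi,\omega}$ be the image of $\theta_{\sigma^n\xi}$ under $y\mapsto(A^n_\xi)^{-1}(y)-\pi_\xi(\omega)$. By \eqref{e-aff},
\begin{equation}\label{e-scen}
\eta^n_{T^n(\xi,\omega)}=\Dil_{1/\lambda_n(\xi,\omega)}\Tr_{\pi_\xi(\omega)}\theta_\xi .
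\end{equation}

\begin{lem}\label{lem-mart}
For almost every $(\xi,\omega)$ the limit $\eta_{\xi,\omega}=\lim_n(\eta^n_{\xi,\omega})^*$ exists and has $0$ in its support. At such points,
\begin{equation}\label{e-equi}
\eta_{\xi,\tilde\omega}=\big(\Tr_{\pi_\xi(\tilde\omega)-\pi_\xi(\omega)}\eta_{\xi,\omega}\big)^*,\qquad \eta_{T^n(\xi,\omega)}=\big(\Dil_{1/\lambda_n(\xi,\omega)}\eta_{\xi,\omega}\big)^* .
\end{equation}
\end{lem}

\begin{proof}
Consider the suspension flow of $T$ under the roof $-\log|\lambda_1|$, with points $(\xi,\omega,s)$. Let $\mathbf m$ be the product of its invariant probability, the uniform measure on signs $\varsigma=\pm1$, and Lebesgue measure in a variable $v\in\R$. Put $B(y)=v+\varsigma e^s(y-\pi_\xi(\omega))$.

Flowing back for time $t$ leads to a point $(\xi',\omega',s')$ with $(\xi',\omega')=T^{-n}(\xi,\omega)$, $n=n(t)$. The map $B'=B\circ(A_\xi^n)^{-1}$ has the form $y\mapsto\varsigma'e^{t+s'}y+v'$, and it sends $\pi_{\xi'}(\omega')$ to $v$. Let $\mathcal F_t$ be generated by $\xi'$, $\omega_1'$ and $B'$. These data determine the corresponding data for every larger $t$, so $\mathcal F_t$ decreases.

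The vector $(\xi',\omega',s',\varsigma',v')$ again has distribution $\mathbf m$. So, given $\mathcal F_t$, the sequence $\sigma\omega'$ has law $\PP$. For $n\ge1$, the conditional law $\zeta_t$ of $v$ is therefore the image of $\eta^{n-1}_{\xi,\omega}$ under $y\mapsto v+\varsigma e^sy$.

Let $g>0$ be a continuous probability density on $\R$, and let $F\in C_c(\R)$ be non-negative. For the probability $g(v)\,d\mathbf m$, the conditional expectation of $F(v)/g(v)$ given $\mathcal F_t$ is $\zeta_t(F)/\zeta_t(g)$. By the reverse martingale theorem it converges almost everywhere along $t\in(a_-/2)\N$, and the limit is positive almost everywhere on $\{F(v)>0\}$. Along these times $n(t)$ takes all large values.

Letting $F$ run through a countable dense family, we see that $\zeta_t/\zeta_t(g)$ converges to a Radon measure with $v$ in its support. Fubini's theorem gives the first assertion. The relations \eqref{e-equi} are limits of the corresponding identities for the measures $\eta^n$.
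\end{proof}

Let $E_z$ be the closed group of those $v$ for which $\Tr_v\eta_z$ is proportional to $\eta_z$. Then $E_{Tz}=\lambda_1(z)^{-1}E_z$. By Poincar\'e recurrence, $E_z$ is almost never infinite cyclic. By ergodicity, either $E_z=\R$ almost everywhere or $E_z=\{0\}$ almost everywhere.

\begin{lem}\label{lem-full}
If $E_z=\R$ almost everywhere, then $\gamma=1$.
\end{lem}

\begin{proof}
In this case $\eta_z$ is proportional to $e^{\beta(z)y}dy$, with $\beta(Tz)=\lambda_1(z)\beta(z)$. Recurrence forces $\beta=0$. Put
$$M_n=\theta_\xi\big(B(\pi_\xi(\omega),|\lambda_n|)\big)/|\lambda_n| .$$
By \eqref{e-scen} and the invariance of $\PP^2$, the ratio $M_{n+1}/M_n$ tends to $1$ in probability. It is at most $e^{a_+}$. Hence $\int\log^+M_n\,d\PP^2=o(n)$. Since $n^{-1}\log|\lambda_n|$ converges almost everywhere to a negative constant, this gives $\HH(t)\ge t-o(t)$. The bound $\gamma\le1$ is trivial.
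\end{proof}

\begin{lem}\label{lem-rigid}
If $E_z=\{0\}$ almost everywhere, then
$$\iint H\big((\pi_{\xi'})_t\,\big|\,(\pi_\xi)_t\big)\,d\PP(\xi)\,d\PP(\xi')=o(t).$$
\end{lem}

\begin{proof}
Write $Y=\pi_\xi(\omega)$ and $Y'=\pi_{\xi'}(\omega)$. Since $\lambda$ is H\"older, $\lambda_n(\xi',\omega)/\lambda_n(\xi,\omega)$ converges uniformly to a continuous, nowhere vanishing function $\psi(\xi,\xi',\omega)$.

Fix $m>a_+$. By Lusin's theorem there is a compact set $K\subset\Omega^2$ of measure above $1-m^{-2}$ on which Lemma \ref{lem-mart} holds, $\eta_z$ is continuous and $E_z=\{0\}$. Let $n=n(t)$ be the largest integer with $e^t|\lambda_n(\xi,\omega)|\ge1$. Call $\omega$ \emph{good at $t$} if both $T^n(\xi,\omega)$ and $T^n(\xi',\omega)$ lie in $K$.

{\sl Claim.} There are $k$ and $t_0$, independent of $\xi,\xi'$, with the following property. If $t\ge t_0$, the points $\omega,\tilde\omega$ are good at $t$, $\omega|k=\tilde\omega|k$, and $|\tilde Y-Y|$, $|\tilde Y'-Y'|\le e^{-t}$, then
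\begin{equation}\label{e-claim}
|(\tilde Y'-Y')-\psi\cdot(\tilde Y-Y)|\le e^{-t-m}.
\end{equation}
Here tildes indicate evaluation at $\tilde\omega$.

To see this, put $\mu=(\Dil_{e^t}\eta_{\xi,\omega})^*$ and $\mu'=(\Dil_{e^t/\psi}\eta_{\xi',\omega})^*$. Put also $v=e^t(\tilde Y-Y)$ and $v'=e^t(\tilde Y'-Y')/\psi$, which are bounded. By \eqref{e-equi},
\begin{equation}\label{e-two}
\tilde\mu=(\Tr_v\mu)^*,\qquad\tilde\mu'=(\Dil_{\psi/\tilde\psi}\Tr_{v'}\mu')^* .
\end{equation}
Again by \eqref{e-equi}, $\mu$ and $\mu'$ are normalized dilates of $\eta_{T^n(\xi,\omega)}$ and $\eta_{T^n(\xi',\omega)}$. The two dilation factors are bounded away from $0$ and $\infty$. As $t\to\infty$, their ratio tends to $1$ and the distance between the two points of $K$ tends to $0$.

Suppose that the claim fails along a sequence with $k,t\to\infty$. On a subsequence, $\mu$ and $\mu'$ have a common limit $\mu_\infty$, which is a normalized dilate of some $\eta_z$ with $z\in K$. Likewise $\tilde\mu$ and $\tilde\mu'$ have a common limit. Also $\psi/\tilde\psi\to1$, while $v$ and $v'$ have different limits. By \eqref{e-two}, two different translates of $\mu_\infty$ are proportional. This contradicts $E_z=\{0\}$ and proves the claim.

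By \eqref{e-claim}, on the good set the data $Y'_t$, $Y_{t+m}$ and $\omega|k$ leave at most $C$ possibilities for $Y'_{t+m}$, with $C$ independent of $m$. Hence for $t\ge t_0$,
$$H\big(Y'_{t+m}\,\big|\,Y'_t,\,Y_{t+m},\,\omega|k\big)\le C+m\,\PP(\omega\text{ is not good at }t).$$
We sum this over the multiples $t$ of $m$ below $t_1$, and average over $\xi,\xi'$. The integers $n(t)$ are distinct and at most $t_1/a_-$. So the mean number of these $t$ at which $\omega$ is not good is at most $2m^{-2}(t_1/a_-+1)$. By the chain rule, the mean of $H(Y'_{t_1}|Y_{t_1})$ is at most $Ct_1/m+O_m(1)$. Since $m$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-proj}]
By Lemma \ref{lem-full} we may assume that $E_z=\{0\}$ almost everywhere. Let $C$ be the constant in \eqref{e-sep}, and put $C_1=C+a_++1$ and $t=C_1n$. Take a tuple satisfying \eqref{e-sep}.

Suppose that $\omega,\omega'$ have the same first $i$ letters, where $n_*\le i<n$, and that $(\pi_{\xi^j})_t$ agrees at $\omega$ and $\omega'$ for every $j$. By \eqref{e-aff} and \eqref{e-sep}, $\omega'_{i+1}$ is then a neighbour of $\omega_{i+1}$. So the variables $(\pi_{\xi^j})_t$ determine $\omega|n$ up to $O(Q^n)$ choices. Thus for every $\xi$,
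$$H\big(\omega|n\,\big|\,(\pi_\xi)_t\big)\le n\log Q+O(1)+\sum_{j=1}^\ell H\big((\pi_{\xi^j})_t\,\big|\,(\pi_\xi)_t\big).$$

Average over $\xi$ and over the given set of tuples. By Lemma \ref{lem-rigid}, the right side becomes $n\log Q+o(n)$. The left side equals
$$n\log\#\A+H\big((\pi_\xi)_t\,\big|\,\omega|n\big)-H\big((\pi_\xi)_t\big).$$
By \eqref{e-aff}, the mean of the middle term is at least $\HH(t-na_+)-O(1)$. Therefore
$$\HH(C_1n)\ge\HH\big((C_1-a_+)n\big)+n\log(\#\A/Q)-o(n).$$
Dividing by $n$ and taking lower limits gives $\gamma a_+\ge\log(\#\A/Q)$.
\end{proof}

\end{document}
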